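\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathop{}\!{d}}
\newcommand{\Hrad}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\title[The Y-partition and the sum of eigenvalues]
  {The Y-partition of the disc minimizes\\ the sum of the eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first Dirichlet eigenvalues of three disjoint open subsets
of the unit disc add up to at least $3j_{3/2,1}^2$. Up to sets of zero
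capacity, equality holds only for three equal sectors. The Y-partition is
therefore the unique minimal three-partition for every $p$-mean of the
eigenvalues, $1\le p\le\infty$. The case $p=\infty$ is a recent theorem of
Sundqvist, and the cases $p<\infty$ confirm numerical predictions of Bogosel
and Bonnaillie-No\"el. We deduce the result from a sharp weighted
Faber--Krahn inequality for a single subset of the disc, whose extremal sets
are the sectors of opening $2\pi/3$. Its proof combines a free boundary
problem on each ray with the antiperiodic Poincar\'e inequality in the angle.
It uses neither the three-partition theorem for the sphere nor the
regularity theory of minimal partitions.
\end{abstract}

\maketitle

\section{Introduction}

Three equal sectors minimize the largest first eigenvalue among
three-partitions of the disc~\cite{Sundqvist}. For the sum of the eigenvalues
there are more competitors to exclude, since one cell may gain more than the
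others lose. We rule this out with a lower bound for the eigenvalue of one
cell that is affine in a weighted area of that cell. The three bounds can
then be added.

\subsection{The disc problem and the main statements}
Let $B\subset\R^2$ be the open unit disc, with polar coordinates $(r,\phi)$.
For a nonempty open set $D\subset B$, let $\lambda_1(D)$ be its first
Dirichlet eigenvalue. We view $H^1_0(D)$ as a subspace of $H^1_0(B)$. By a
\emph{three-partition} we mean any three pairwise disjoint nonempty open
subsets of $B$. They need not be connected or regular, and they need not fill
the disc. For $1\le p\le\infty$, put
\begin{equation}\label{eq:energy}
 \mathfrak L_{3,p}(B)=\inf_{(D_1,D_2,D_3)}
 \Bigl(\frac13\sum_{i=1}^3\lambda_1(D_i)^p\Bigr)^{1/p},
\end{equation}
where the mean is read as a maximum when $p=\infty$.

With $j_{\nu,n}$ denoting the positive zeros of $J_\nu$, set
\[
 \nu=\frac32,\qquad \kappa=j_{3/2,1},\qquad L=\kappa^2=20.19072\ldots.
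\]
The sector
$\Sigma(\phi_0)=\{0<r<1,\ \phi_0<\phi<\phi_0+2\pi/3\}$ has first eigenvalue
$L$. Three disjoint sectors of this kind form a \emph{Y-partition}.

\begin{theorem}\label{thm:main}
Every three-partition of the unit disc satisfies
\[
 \lambda_1(D_1)+\lambda_1(D_2)+\lambda_1(D_3)\ge3j_{3/2,1}^2,
\]
and $\mathfrak L_{3,p}(B)=j_{3/2,1}^2$ for all $1\le p\le\infty$. For each
such $p$, a three-partition attains the infimum in~\eqref{eq:energy} if and
only if there is a Y-partition $(\Sigma_1,\Sigma_2,\Sigma_3)$ with
\begin{equation}\label{eq:cells}
 D_i\subset\Sigma_i,\qquad H^1_0(D_i)=H^1_0(\Sigma_i),\qquad i=1,2,3.
\end{equation}
\end{theorem}

The theorem follows from a stronger statement about one function. Let $\rho$
be the positive multiple of $J_{3/2}(\kappa r)$ with
$\int_0^1\rho^2\dd r/r=1$. Define a probability measure $\omega$ on $B$ and a
constant $\Lambda$ by
\[
 \dd\omega=\frac{\rho(r)^2}{2\pi r}\dd r\dd\phi,
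 \qquad
 \Lambda=\frac{\nu^2}{\int_0^1\rho^2r\dd r}=8.77405\ldots.
\]

\begin{theorem}\label{thm:FK}
Every nonnegative nonzero $u\in H^1_0(B)$ satisfies
\begin{equation}\label{eq:FK}
 \frac{\int_B\abs{\nabla u}^2}{\int_Bu^2}
 \ge L+6\Lambda\Bigl(\frac13-\omega(\{u>0\})\Bigr).
\end{equation}
Equality holds exactly for the positive multiples of the functions
\begin{equation}\label{eq:state}
 \rho(r)\sin\bigl(\nu(\phi-\phi_0)\bigr)\mathbf 1_{\Sigma(\phi_0)},
 \qquad\phi_0\in\R.
\end{equation}
In particular, $\lambda_1(D)\ge L+6\Lambda(\frac13-\omega(D))$ for every
nonempty open $D\subset B$.
\end{theorem}

\subsection{The idea of the proof}
To the restriction of $u$ to a ray we attach two numbers: the weighted length
$s$ of its positivity set and its component $f$ along $\rho$. The angular
energy on the ray is at least $(\partial_\phi f)^2/s$. This is a Dirichlet
energy on a circle with line element $s\dd\phi$, and the length of that
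circle is $2\pi\omega(\{u>0\})$.

The main step is a matching lower bound for the radial energy in terms of
$sf^2$. We obtain it from a one-dimensional minimization problem. A dilation
shows that a minimizer is positive precisely on an interval $(\delta,1)$.
Two comparison functions then show that it is a multiple of $\rho$.

One difficulty remains. If a cell contains or surrounds the origin, then $f$
may have no zero, and the Dirichlet Poincar\'e inequality does not apply. We
show that rays with small $s$ have a surplus of radial energy. The surplus
pays for multiplying $f$ by a phase that turns through $\pi$. The resulting
function is antiperiodic, and it obeys the same Poincar\'e inequality as a
function with a zero.

\subsection{Background}
Existence and regularity of optimal spectral partitions were established
in~\cite{BBH,CTV,CL,HHT}. For $p=\infty$, the optimality of the Y-partition
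of the disc was conjectured by Helffer and Hoffmann-Ostenhof~\cite{HHdisc}
and proved, together with uniqueness, by
Sundqvist~\cite[Theorem~1.1]{Sundqvist}. That theorem is the closest earlier
result.

The means in~\eqref{eq:energy} increase with $p$ and coincide on the
Y-partition. Thus $p=1$ is the strongest case of Theorem~\ref{thm:main} and
$p=\infty$ is the weakest. In general the two problems have different
solutions. Helffer and Hoffmann-Ostenhof~\cite{HHtwo} gave a criterion for
this and applied it to two-partitions of the equilateral triangle. The
computations in~\cite{BBsum} indicate that the solutions also differ for
three cells in the square and for six cells in the disc.

For the disc with two to five cells, Bogosel and Bonnaillie-No\"el found
equal sectors numerically, both for $p=1$ and for large $p$, and they pointed
out that a proof for $p=1$ would settle every~$p$;
see~\cite[Sections~2.5 and~3.2]{BBp}. Theorem~\ref{thm:main} provides this
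proof for three cells. By comparison, the classical Faber--Krahn inequality
gives $\mathfrak L_{3,1}(B)\ge3j_{0,1}^2\approx17.35$.

\subsection{Earlier methods and the present inequality}
Sundqvist transplants the disc to the sphere and applies the min--max theorem
of Helffer, Hoffmann-Ostenhof, and Terracini~\cite{HHTsphere}. The
transplantation tells whether a Rayleigh quotient lies below a threshold, but
it changes $L^2$ norms and so does not compare sums. Moreover, the spherical
statement for the sum is Bishop's conjecture~\cite{Bishop}, which to our
knowledge is open. We take two things from~\cite{Sundqvist}: the measure
$\rho^2\dd r/r$, which defines the transplantation there, and the passage
from ground states to form domains. That paper also treats the harmonic
oscillator for $p=\infty$. We make no claim about the oscillator or the
sphere.

Adding single-cell bounds is the method of Friedland and Hayman~\cite{FH} for
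two cells on a sphere. Payne and Weinberger~\cite{PW} proved a weighted
Faber--Krahn inequality with extremal sectors, for domains confined to a
given wedge. In Theorem~\ref{thm:FK} no wedge is prescribed, and the weight
is rotation invariant. Our radial problem has a free boundary of
Alt--Caffarelli type~\cite{AC}. Antiperiodic functions are familiar from the
Aharonov--Bohm approach to minimal partitions~\cite{BHH}.

\subsection{Organization}
Section~\ref{sec:profile} collects properties of $\rho$.
Section~\ref{sec:ray} proves the radial inequality, and
Section~\ref{sec:small} strengthens it for small supports. Both theorems are
proved in Section~\ref{sec:proofs}.

\section{The radial model state}\label{sec:profile}

\subsection{Notation and constants}
A dot denotes $r\,\mathrm d/\mathrm dr$. Let $\Hrad$ be the space of radial
functions in $H^1_0(B)$, and write
\[
 \ip{u,v}=\int_0^1uv\,r\dd r,\qquad \norm u^2=\ip{u,u},\qquad
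 E(u)=\int_0^1(u')^2r\dd r.
\]
Functions in $\Hrad$ are continuous on $(0,1]$, and $C_c^\infty(0,1)$ is
dense in $\Hrad$. The operator $H=-\Delta$ of the form $E$ has eigenvalues
$\mu_n=j_{0,n}^2$. We normalize its eigenfunctions by $\norm{\psi_n}=1$ and
$e_n:=\psi_n(0)=\sqrt2/\abs{J_1(j_{0,n})}$. Set
\[
 g=\frac{\rho}{r^2},\qquad S(r)=\int_r^1\rho(t)^2\frac{\dd t}t,\qquad
 \sigma=\frac\rho S.
\]
Bessel's equation reads $(L-H)\rho=\nu^2g$. We write $\rho=\tau\Pi$, where
$\tau(r)=cr^{3/2}$ and
\begin{equation}\label{eq:product}
 \Pi(r)=\frac{3(\sin\kappa r-\kappa r\cos\kappa r)}{(\kappa r)^3}
 =\prod_{n\ge1}\Bigl(1-\frac{r^2}{z_n^2}\Bigr),
 \qquad z_n=\frac{j_{3/2,n}}\kappa.
\end{equation}
Here $z_1=1$, $z_2^2>2$, and $\sum z_n^{-2}=L/10$.

Every integral for which we quote a numerical value is the integral of a
polynomial times $\Pi^2$. It is evaluated termwise from the alternating
series
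\begin{equation}\label{eq:series}
 \Pi(r)^2=\sum_{k\ge0}\frac{72(k+1)}{(k+3)(2k+4)!}(-4Lr^2)^k.
\end{equation}
We use the following values, truncated after the last digit shown:
\begin{gather*}
 \mu_1=5.78318,\quad\mu_2=30.47126,\quad\mu_3=74.887,\quad
 e_1=2.72410,\quad e_2=4.15621,\\
 c^2=24.381,\qquad\norm g^2=10.147,\qquad L_*:=L+2\Lambda=37.7388,\\[1mm]
 \begin{array}{c|cccccc}
 r&0.25&0.4&0.41&0.5&0.6&0.75\\\hline
 S(r)&0.8908&0.6461&0.6262&0.4416&0.2524&0.0653
 \end{array}
\end{gather*}

\subsection{Elementary estimates}

\begin{lemma}\label{lem:profile}
The model state has the following properties.
\begin{enumerate}
\item[(a)] $\dot\rho/\rho$ is decreasing, and
$\dot\rho/\rho\le\nu-2r^2/(1-r^2)-2r^2\le\nu-4r^2$.
\item[(b)] $\rho^2/(1-S)$ is decreasing and at most $3(1-r^2)^{3/2}$.
\item[(c)] On $(0,\frac25]$, we have $\rho^2/S\le c^2r^3$, and $\rho^2/r^\nu$
is increasing.
\item[(d)] On $(0,\frac14]$, we have $\sigma\le1.001\tau$.
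\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:product}, $\dot\rho/\rho=\nu-\sum2r^2/(z_n^2-r^2)$. Since
$\sum_{n\ge2}z_n^{-2}>1$, this gives~(a).

The quotient in~(b) is the mean of $2\dot\rho/\rho$ over $(0,r)$ with respect
to $\rho^2\dd t/t$, so it decreases. By~(a), the dot derivative of
$\frac13\rho^2(1-r^2)^{-3/2}$ is at most
$\rho^2(1-r^2)^{-3/2}(1-\frac53r^2)\le\rho^2$. Integration gives the bound.

The first claim in~(c) says that $\Pi^2\le S$. We have
$\Pi^2\le e^{-Lr^2/5}$. For $r\le\frac13$ this is at most
$(1+4r^2)^{-1}\le1-c^2r^3/3\le S$. For $r\ge\frac13$ it is less than
$0.64<S(\frac25)$. The second claim follows from
\[
 \nu-\frac{\dot\rho}\rho\le\frac{2r^2}{1-r^2}+\frac{(L/5-2)r^2}{1-r^2/2}
 <\frac34,\qquad r\le\frac25.
\]
Finally, (c) shows that the dot derivative of $\log(\Pi/S)$ is at most
$c^2r^3-Lr^2/5$. Hence $\log(\sigma/\tau)\le r^2(c^2r/3-L/10)<0.0009$ for
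$r\le\frac14$.
\end{proof}

\begin{lemma}\label{lem:interval}
Let $u\in\Hrad$ vanish outside $(\delta,\delta+\ell)$, with $\norm u=1$. Then
$E(u)\ge\mu_1/\ell^2$. If $\delta>0$, then also
$E(u)\ge\pi^2/\ell^2-1/(4\delta^2)$.
\end{lemma}

\begin{proof}
By density we may take $u\in C_c^\infty(\delta,\delta+\ell)$. For
$y=\sqrt r\,u$ we have $\int y^2\dd r=1$ and
$E(u)=\int((y')^2-y^2/(4r^2))\dd r$. The second bound is now immediate.
Replacing $r$ by $r-\delta$ in the potential lowers the integral and gives
the radial form of a disc of radius $\ell$. This proves the first bound.
\end{proof}

\section{A sharp inequality on a ray}\label{sec:ray}

For nonnegative nonzero $u\in\Hrad$, define
\[
 f(u)=\ip{u,g}=\int_0^1u\rho\frac{\dd r}r,\qquad
 s(u)=\int_{\{u>0\}}\rho^2\frac{\dd r}r,
\]
and
\[
 X(u)=\Bigl(\frac{\nu^2s(u)f(u)^2}{\Lambda\norm u^2}\Bigr)^{1/3},\qquad
 \FF(u)=\frac{E(u)}{\norm u^2}+3\Lambda X(u).
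\]
Then $X(\rho)=1$ and $\FF(\rho)=(L-\Lambda)+3\Lambda=L_*$. For $x>0$ and
$K=\nu/x$, the inequality $X^3/x^2+2x\ge3X$ gives
\begin{equation}\label{eq:linear}
 \frac{E(u)+K^2s(u)f(u)^2}{\norm u^2}+2\Lambda x\ge\FF(u),
\end{equation}
with equality if and only if $x=X(u)$.

\begin{proposition}\label{prop:ray}
Every nonnegative nonzero $u\in\Hrad$ satisfies $\FF(u)\ge L_*$. Equality
holds only for multiples of $\rho$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The form of a minimizer}
A normalized minimizing sequence for $\FF$ has a subsequence that converges
weakly in $\Hrad$, strongly in $L^2$, and pointwise on $(0,1)$. The
functional $f$ is continuous on $L^2$, and $s$ is lower semicontinuous by
Fatou's lemma. Hence a minimizer $u$ exists. Fix one with $\norm u=1$, write
$E,f,s$ for $E(u),f(u),s(u)$, and set
\[
 x=X(u),\qquad K=\frac\nu x,\qquad d=2\Lambda(1-x),\qquad
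 \lambda=L+d=L_*-2\Lambda x.
\]
We must show that $u$ is a multiple of $\rho$. Since $\FF(u)\le L_*$,
\begin{equation}\label{eq:Ebound}
 \mu_1\le E\le L_*-3\Lambda x=L-\Lambda+\tfrac32d.
\end{equation}
In particular, $-3.76<d<2\Lambda$ and $x<1.215$. By~\eqref{eq:linear}, $u$
also minimizes
\begin{equation}\label{eq:quotient}
 \frac{E(v)+K^2s(v)f(v)^2}{\norm v^2}
\end{equation}
over nonnegative $v\ne0$, and the minimum $\lambda'$ is at most $\lambda$.

\begin{lemma}\label{lem:minimizer}
There is a $\delta\in[0,\frac12)$ such that $\{u>0\}=(\delta,1)$. On this
interval, $\Delta u+\lambda'u=K^2sfg$. If $\delta>0$, then
$\dot u(\delta+)\ge Kf\rho(\delta)$. Moreover,
\begin{equation}\label{eq:delta}
 \delta<0.23\ \text{ if }d\le0,\qquad
 \delta<0.4\ \text{ if }d\le8.5,\qquad
 \delta<0.41\ \text{ if }d\le10.2.
\end{equation}
\end{lemma}

\begin{proof}
If $\{u>0\}$ were disconnected, we could split $u$ into two nonzero parts
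with disjoint positivity sets. The energy and the squared norm are additive,
while $sf^2$ is strictly superadditive. One part would then have a smaller
quotient~\eqref{eq:quotient}. Thus $\{u>0\}$ is an interval $(\delta,b)$.

Suppose that $b<1$, and put $y=(1-b^2)^{1/2}$. We differentiate along the
dilations $u(e^{-\varepsilon}r)$ at $\varepsilon=0$. The energy is constant,
and the squared norm is $e^{2\varepsilon}$. Lemma~\ref{lem:profile}(a) gives
$f'\le\nu f$, and part~(b) gives
\[
 \frac{s'}s=\frac{\rho(b)^2-\rho(\delta)^2}{S(\delta)-S(b)}
 \le\frac{\rho(b)^2}{1-S(b)}\le3y^3.
\]
Using~\eqref{eq:Ebound}, we obtain
\[
 3\FF'\le-6E+3\Lambda x(1+3y^3)\le L_*(1+3y^3)-E(7+3y^3).
\]
Now $E\ge\mu_1/b^2$. Also $7b^2(1+3y^3)\le7+3y^3$, because $18y-21y^3<7$ for
$y\ge0$. Since $L_*<7\mu_1$, it follows that $\FF'<0$, which is impossible.
Hence $b=1$.

Variations in $C_c^\infty(\delta,1)$ leave $s$ unchanged and give the
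equation. If $\delta>0$, fix $0<\eta<1$. Replace $u$ by zero on
$(\delta,\delta+\eta\varepsilon)$ and interpolate linearly on
$(\delta+\eta\varepsilon,\delta+\varepsilon)$. This
changes~\eqref{eq:quotient} by
\[
 \frac{\eta\varepsilon}\delta
 \Bigl(\frac{\dot u(\delta+)^2}{1-\eta}-K^2f^2\rho(\delta)^2\Bigr)
 +o(\varepsilon).
\]
Letting $\varepsilon\downarrow0$ and then $\eta\downarrow0$ gives the
boundary inequality.

By Lemma~\ref{lem:interval}, $E\ge\pi^2(1-\delta)^{-2}-(2\delta)^{-2}$ when
$\delta>0$. The right-hand side increases with $\delta$. At $\delta=0.23$,
$0.4$, $0.41$, $0.5$ it exceeds $11.9$, $25.8$, $26.8$, $38.4$. For $d=0$,
$8.5$, $10.2$, $2\Lambda$ the upper bound in~\eqref{eq:Ebound} is less than
$11.5$, $24.2$, $26.8$, $37.8$. This proves the bounds on $\delta$.
\end{proof}

\subsection{An explicit test for large \texorpdfstring{$d$}{d}}

\begin{lemma}\label{lem:large}
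We have $d<8.5$.
\end{lemma}

\begin{proof}
Let $\chi=r-r^3/3$. Bessel's equation and Lemma~\ref{lem:profile}(a) give
\[
 (\Delta+\lambda)(\rho\chi)
 =\Bigl((\nu^2+dr^2)\chi+\ddot\chi+2\frac{\dot\rho}\rho\dot\chi\Bigr)g
 \le M(d)g,
\]
where
\[
 M(d)=\max_{0\le r\le1}
 \Bigl(\frac{25}4r+\Bigl(d-\frac{59}4\Bigr)r^3+\Bigl(4-\frac d3\Bigr)r^5\Bigr).
\]
The function $M$ is convex, with slope at most $\frac23$. The critical points
of the polynomial solve a quadratic equation in $r^2$, and we find
$M(8.5)<2.5$ and $M(10.2)<2.92$.

Test the equation in Lemma~\ref{lem:minimizer} with $\rho\chi$. Using
$u\ge0$, $\lambda'\le\lambda$, and the boundary inequality, we get
\begin{equation}\label{eq:test}
 M(d)\ge T(\delta),\qquad T=K^2Sm+K\rho^2\chi,\qquad
 m(r)=\int_r^1\chi\rho^2\frac{\dd t}t.
\end{equation}
If $\delta=0$, there is no boundary term, and~\eqref{eq:test} holds by
density. Since $m\ge\chi S$ and $\dot\chi\le\chi$,
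\[
 \dot T\le K\rho^2\chi\,(4-8r^2-2KS).
\]

Suppose that $d\ge8.5$. Then $K=3\Lambda/(2\Lambda-d)>2.909$. For
$r\le\frac13$ we have $S\ge1-c^2/81>0.69$, so $\dot T\le0$. For
$r\ge\frac13$ we have $\dot T\le0$ wherever $KS\ge1.56$.

Let first $d\le10.2$. Then $\delta<0.41$, and $T$ decreases on $(0,0.41]$.
The series~\eqref{eq:series} gives $m(0.41)>0.318$ and
$(\rho^2\chi)(0.41)>0.317$. Hence $T(\delta)\ge0.199K^2+0.317K$. This is a
convex function of $d$, with value above $2.6$ and slope above $0.47$ at
$d=8.5$. By convexity, $M(d)\le2.5+\frac14(d-8.5)$ on $[8.5,10.2]$. This
contradicts~\eqref{eq:test}.

Let now $d>10.2$, and write $d=10.2+(2\Lambda-10.2)y$ with $0<y<1$. Then
$K>3.582/(1-y)$, and $T$ decreases on $(0,\frac12]$. Here
$m(\frac12)>0.2404$ and $(\rho^2\chi)(\frac12)>0.466$. Therefore
\[
 T(\delta)\ge0.106K^2+0.466K\ge3.02+4.38y+5.7y^2>2.92+4.9y\ge M(d),
\]
which again contradicts~\eqref{eq:test}.
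\end{proof}

\subsection{A comparison function below the second eigenvalue}
We now know that $\mu_1<\lambda<\mu_2$ and $\delta<\frac25$. Let
$q(v)=E(v)-\lambda\norm v^2$. This form is not nonpositive on any
two-dimensional subspace of $\Hrad$, and $q(u)\le-K^2sf^2<0$. Hence $q\ge0$
on the $q$-orthogonal complement of $u$. It follows that
\begin{equation}\label{eq:reverse}
 -q(\theta)\le\frac{q(u,\theta)^2}{K^2sf^2},\qquad\theta\in\Hrad.
\end{equation}

To choose $\theta$, put
\[
 J(r)=J_0(\sqrt\lambda\,r),\qquad
 \Phi(r)=\nu\int_0^r\rho J\frac{\dd t}t,\qquad Y=\nu(\lambda-H)^{-1}g.
\]
On $(0,\frac25]$ we have $0<J\le1$ and $0<\Phi\le\tau$. Let
\[
 N=\log(1/r)+\lambda(H-\lambda)^{-1}\log(1/r).
\]
This is the Green function of $H-\lambda$ with pole at the origin. Thus
$\nu\ip{N,g}=-Y(0)$, and $N=\log(1/r)+\Gamma+o(1)$ at the origin for some
constant $\Gamma$. For a parameter $\beta\in\R$, define
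\[
 \Theta=Y+\beta N,\qquad
 F=\dot\Theta-\frac{\dot J}J\Theta=\frac{\Phi-\beta}J.
\]
The last equality is the Wronskian identity for
$(\Delta+\lambda)\Theta=\nu g$.

For $0<r_0\le\frac25$, let $\theta=\Theta$ on $[r_0,1]$ and
$\theta=\Theta(r_0)J/J(r_0)$ on $(0,r_0]$. Integration by parts gives
\begin{equation}\label{eq:source}
 -q(\theta,v)=\nu\int_{r_0}^1v\rho\frac{\dd r}r+F(r_0)v(r_0),
 \qquad v\in\Hrad.
\end{equation}
Take $v=\theta$ and call the result $Z(r_0)$. From
$\dot F=\nu\rho-F\dot J/J$ we get $\dot Z=F^2$. Together with the behaviour
of $\Theta$ at the origin, this yields
\begin{equation}\label{eq:Z}
 Z(r_0)=Z_0+\beta^2\log r_0+\int_0^{r_0}(F^2-\beta^2)\frac{\dd r}r,
\end{equation}
where
\[
 Z_0=\nu\ip{Y,g}-2\beta Y(0)-\beta^2\Gamma.
\]
When $\beta=0$ we also allow $r_0=0$, with $\theta=Y$, $Z(0)=Z_0$, and no
boundary term in~\eqref{eq:source}.

Suppose that $r_0=\delta$ or $F(r_0)=0$. Then~\eqref{eq:source} and $u\ge0$
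give $\abs{q(\theta,u)}\le\nu f$. By~\eqref{eq:reverse}, $Z(r_0)\le x^2/s$.
Since $1/s=1/S(\delta)=1+\int_0^\delta\sigma^2\dd r/r$, we conclude that
\begin{equation}\label{eq:key}
 Z(r_0)-x^2\int_0^\delta\sigma^2\frac{\dd r}r\le x^2
 \qquad\text{if }r_0=\delta\text{ or }F(r_0)=0.
\end{equation}
The next two lemmas bound $Z_0$ and $F$ from below. They will allow us to
violate~\eqref{eq:key} unless $d=\delta=0$.

\begin{lemma}\label{lem:spectral}
If $\beta=\gamma d$ with $0\le\gamma\le0.035$, then
$Z_0\ge x^2+d^2h(\gamma,d)+1.36\beta^2$, where
\[
 h(\gamma,d)=\frac{(0.2965+2.724\gamma)^2}{14.408+d}
 -\frac{(0.1613-4.156\gamma)^2}{10.28-d}-0.0085\gamma-0.00325.
\]
\end{lemma}

\begin{proof}
Let $a_n=\ip{\rho,\psi_n}/\nu$. The equation $(L-H)\rho=\nu^2g$ gives
\begin{equation}\label{eq:moments}
 \sum a_n^2=\frac1\Lambda,\qquad\sum a_n^2(L-\mu_n)=1,\qquad
 \sum a_n^2(L-\mu_n)^2=\nu^2\norm g^2,
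\end{equation}
as well as $\nu Y=\rho-d(\lambda-H)^{-1}\rho$. Evaluation at the origin is
continuous on the domain of $H$. Hence
\[
 \nu\ip{Y,g}=1-\frac d\Lambda+d^2\sum\frac{a_n^2}{\lambda-\mu_n},\qquad
 -Y(0)=d\sum\frac{a_ne_n}{\lambda-\mu_n}.
\]
Since $x=1-d/(2\Lambda)$, it follows that
\begin{equation}\label{eq:Z0}
 Z_0-x^2=d^2\Bigl(\sum\frac{a_n^2+2\gamma a_ne_n}{\lambda-\mu_n}
 -\gamma^2\Gamma-\frac1{4\Lambda^2}\Bigr).
\end{equation}

We first estimate $\Gamma$. We have $\ip{\log(1/r),\psi_n}=e_n/\mu_n$ and
$\norm{\log(1/r)}^2=\frac14$, so $\sum_{n\ge3}e_n^2/\mu_n^2<0.00953$. Also
$\mu_n/(\mu_n-\lambda)<1.687$ for $n\ge3$. Therefore
\begin{equation}\label{eq:Gamma}
 \Gamma=\sum\frac{\lambda e_n^2}{\mu_n(\mu_n-\lambda)}
 \le\sum_{n=1}^2\Bigl(\frac{e_n^2}{\mu_n-\lambda}-\frac{e_n^2}{\mu_n}\Bigr)+0.49
 \le\sum_{n=1}^2\frac{e_n^2}{\mu_n-\lambda}-1.36.
\end{equation}

Next, linear combinations of~\eqref{eq:moments} give
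\begin{gather*}
 \sum_{n\ge3}a_n^2(\mu_n-\mu_1)(\mu_n-\mu_2)
 =\nu^2\norm g^2-(2L-\mu_1-\mu_2)-\frac{(L-\mu_1)(\mu_2-L)}\Lambda<2,\\
 a_1^2=A_1^2+\sum_{n\ge3}a_n^2\frac{\mu_n-\mu_2}{\mu_2-\mu_1},\qquad
 a_2^2=A_2^2-\sum_{n\ge3}a_n^2\frac{\mu_n-\mu_1}{\mu_2-\mu_1},
\end{gather*}
where
\[
 A_1^2=\frac{\mu_2-L+\Lambda}{\Lambda(\mu_2-\mu_1)}=0.08796\ldots,\qquad
 A_2^2=\frac{L-\mu_1-\Lambda}{\Lambda(\mu_2-\mu_1)}=0.02600\ldots.
\]
Thus $a_1\ge A_1>0.2965$ and $0.155<\abs{a_2}<0.1613$. For $n\ge3$ we have
$(\mu_n-\mu_2)(\mu_n-\lambda)>(\mu_2-\mu_1)(\lambda-\mu_1)$, so the formula
for $a_1^2$ implies
\[
 \sum_{n\ne2}\frac{a_n^2}{\lambda-\mu_n}\ge\frac{A_1^2}{\lambda-\mu_1}.
\]
By the Cauchy--Schwarz inequality,
\[
 \sum_{n\ge3}\frac{\abs{a_n}e_n}{\mu_n-\lambda}
 \le1.687\Bigl(\frac{2\cdot0.00953}{(\mu_3-\mu_1)(\mu_3-\mu_2)}\Bigr)^{1/2}
 <0.00425.
\]

Finally, $a_2<0$. Indeed, $\dot\rho\psi_1-\rho\dot\psi_1$ vanishes at both
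endpoints, and its dot derivative $(\nu^2-(L-\mu_1)r^2)\rho\psi_1$ is first
positive and then negative. Hence $\rho/\psi_1$ is strictly increasing. The
function $\psi_2$ is orthogonal to $\psi_1$ and changes sign once, from
positive to negative, so $\ip{\rho,\psi_2}<0$.

These estimates and~\eqref{eq:Gamma} show that the bracket in~\eqref{eq:Z0}
is at least
\[
 \frac{(A_1+\gamma e_1)^2}{\lambda-\mu_1}
 -\frac{(\abs{a_2}-\gamma e_2)^2}{\mu_2-\lambda}
 -0.0085\gamma+1.36\gamma^2-0.00325.
\]
Since $\gamma e_2<0.155<\abs{a_2}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:flux}
Let $0\le\alpha<r$, where $r\le0.4$ if $d\ge0$ and $r\le0.23$ if $d<0$. Then
\[
 \frac{\Phi(r)-\Phi(\alpha)}{J(r)}
 >S(\alpha)\bigl(1-(\alpha/r)^\nu\bigr)\sigma(r).
\]
\end{lemma}

\begin{proof}
Put $v=(\Phi-\Phi(\alpha))/(J\sigma)$ and $w=S(\alpha)(1-(\alpha/r)^\nu)$.
Then
\[
 \dot v=\nu S+(V-\nu)v,\qquad\dot w=\nu S(\alpha)-\nu w,\qquad
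 V=\nu-\frac{\dot\rho}\rho-\frac{\dot J}J-\frac{\rho^2}S.
\]
By the product formula for $J_0$, the series
$zJ_1(z)/J_0(z)=z^2/2+z^4/16+z^6/96+\cdots$ has positive coefficients and
converges for $\abs z<j_{0,1}$. Lemma~\ref{lem:profile}(a),(c) therefore
gives
\[
 V-\frac{\rho^2}S\ge
 r^2\Bigl(4+\frac\lambda2+\frac{\lambda^2r^2}{16}+\frac{\lambda^3r^4}{96}
 -48.8r\Bigr).
\]
For $d\ge0$, the bracket is at least $14+25r^2+83r^4-48.8r$, which decreases
on $(0,0.4]$ to a positive value. For $d<0$, we have $\lambda>16$, and the
bracket is at least $12-48.8r>0$. Thus $V>\rho^2/S$. Since $\rho^2/r^\nu$
increases,
\[
 \nu(S(\alpha)-S(r))\le\rho(r)^2\bigl(1-(\alpha/r)^\nu\bigr)<Vw.
\]
Hence $\dot v-\dot w>(V-\nu)(v-w)$. So
$r^\nu(v-w)\exp(-\int_\alpha^rV\dd t/t)$ is strictly increasing. It tends to
zero as $r\downarrow\alpha$, and therefore $v>w$.
\end{proof}

\subsection{The choice of the parameter}

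\begin{proof}[Proof of Proposition~\ref{prop:ray}]
The function $h(0,d)$ decreases in $d$, and $h(0,0.4)>5\cdot10^{-5}$. Thus
$h(0,d)>0$ for $d\le0.4$. We distinguish three ranges.

\smallskip\noindent\emph{The range $d<0$.}
Here $\delta<0.23$ and $1<x<1.215$. Take $r_0=\delta$ and $\beta=\gamma d$,
with $\gamma=0.315\,\delta^{3/2}<0.035$. By Lemma~\ref{lem:profile}(d),
\[
 2\abs\beta=4\Lambda\gamma(x-1)\ge(x^2-1)\sigma\quad\text{on }(0,\delta).
\]
Lemma~\ref{lem:flux} with $\alpha=0$ gives $F\ge\sigma+\abs\beta$ there.
Hence $F^2-\beta^2\ge x^2\sigma^2$. By~\eqref{eq:Z} and
Lemma~\ref{lem:spectral}, the left-hand side of~\eqref{eq:key} is at least
\[
 x^2+d^2\bigl(h(\gamma,d)-\gamma^2\log(1/\delta)\bigr),
\]
where the last term is absent if $\delta=0$. We have
$h(\gamma,d)\ge h(0,d)+0.1\gamma$ and $\gamma\log(1/\delta)<0.08$. This
contradicts~\eqref{eq:key}.

\smallskip\noindent\emph{The range $0.4<d<8.5$.}
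Take $\beta=\gamma d$, with $0<\gamma\le0.03$ to be chosen. Then
$\beta\le0.255$. The bounds $\Pi\ge1-Lr^2/10$ and $J\ge1-\lambda r^2/4$ give
$\Phi\ge(1-4r^2)\tau\ge0.91\tau$ on $(0,0.15]$. In particular,
$\Phi(0.15)>0.26$. So there is an $\alpha<0.15$ with $\Phi(\alpha)=\beta$,
and
\[
 \beta\le\tau(\alpha)\le\beta/0.91.
\]
Take $r_0=\max(\alpha,\delta)$. We have $F<0$ on $(0,\alpha)$, $F(\alpha)=0$,
and $F>0$ on $(\alpha,0.4]$. Since $\dot Z=F^2$, inequality~\eqref{eq:key}
becomes
\begin{equation}\label{eq:middle}
 Z(\alpha)-\int_0^\delta\bigl(x^2\sigma^2-F_+^2\bigr)\frac{\dd r}r\le x^2.
\end{equation}
Let $\alpha_0\le\alpha$ solve $\tau(\alpha_0)=\beta$. On $(0,\alpha_0)$ we
have $F^2\ge(\beta-\tau)^2$. Hence~\eqref{eq:Z} gives
\begin{equation}\label{eq:Zalpha}
 Z(\alpha)\ge Z(\alpha_0)\ge Z_0-\beta^2\Bigl(1+\frac23\log\frac c\beta\Bigr).
\end{equation}

To estimate the integral in~\eqref{eq:middle}, note that
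\[
 1-S(\alpha)\le\tfrac13\tau(\alpha)^2\le0.41\beta^2\le0.056(1-x).
\]
Thus $S(\alpha)-x\ge0.944(1-x)$, and
\[
 1<U:=\frac{S(\alpha)}{S(\alpha)-x}\le U_0:=\frac{18.6}d.
\]
Put $y=(r/\alpha)^\nu$. By Lemma~\ref{lem:flux}, the integrand is at most
$\sigma^2(x^2-S(\alpha)^2(1-1/y)_+^2)$. This is positive precisely when
$y<U$. In that case $\tau=\tau(\alpha)y<0.614<\tau(\frac14)$, so
Lemma~\ref{lem:profile}(d) gives $\sigma\le1.1\beta y$. The integral is
therefore at most
\begin{align*}
 \frac23(1.1\beta)^2\int_0^U\bigl(x^2y^2-S(\alpha)^2(y-1)_+^2\bigr)\frac{\dd y}y
 &=\frac23(1.1\beta)^2S(\alpha)^2(U-1-\log U)\\
 &\le\beta^2\Bigl(0.807(U_0-1)-\frac23\log U_0\Bigr).
\end{align*}
Combine this with \eqref{eq:middle}, \eqref{eq:Zalpha}, and
Lemma~\ref{lem:spectral}. Since $\frac23\log(c/18.6)<-0.884$, we obtain
\begin{equation}\label{eq:G}
 G(\gamma,d):=h(\gamma,d)
 -\gamma^2\Bigl(\frac23\log\frac1\gamma-2.05+\frac{15.1}d\Bigr)\le0.
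\end{equation}
For fixed $\gamma$, the function $(14.408+d)G(\gamma,d)$ is concave on
$0<d<10.28$. So $G(\gamma,\cdot)$ is positive on an interval if it is
positive at the endpoints. Substitution gives
\[
 \begin{array}{c|c|c|c}
 \gamma&[d_-,d_+]&10^4G(\gamma,d_-)&10^4G(\gamma,d_+)\\\hline
 0.004&[0.4,\,1.5]&>3.4&>0.8\\
 0.015&[1.5,\,4]&>2.2&>2.2\\
 0.03&[4,\,8.5]&>3.9&>1.2
 \end{array}
\]
For every $d$ in the present range, one of these three values of $\gamma$
contradicts~\eqref{eq:G}.

\smallskip\noindent\emph{The range $0\le d\le0.4$.}
Take $\beta=0$ and $r_0=\delta$. Then~\eqref{eq:key} and
Lemma~\ref{lem:spectral} give
\[
 d^2h(0,d)+\int_0^\delta(F^2-x^2\sigma^2)\frac{\dd r}r\le0.
\]
Here $x\le1$, and $F>\sigma$ by Lemma~\ref{lem:flux}. Hence $d=\delta=0$.

\smallskip
We have shown that $\lambda=L$, $s=1$, and $q(u)\le-\nu^2f^2$. Since
$q(\rho,v)=-\nu^2\ip{g,v}$, the function $v=u-f\rho$ is $q$-orthogonal to
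$\rho$, and $q(v)=q(u)+\nu^2f^2\le0$. Thus $q$ is nonpositive on the span of
$\rho$ and $v$. As $L<\mu_2$, this forces $v=0$. Every minimizer is therefore
a multiple of $\rho$, and the minimum is $L_*$.
\end{proof}

\section{The surplus for small supports}\label{sec:small}

We now strengthen the radial inequality when $s(u)$ is small. This is the
form in which it is applied to the disc.

\begin{proposition}\label{prop:surplus}
Let $x>0$, $K=\nu/x$, and $\lambda=L_*-2\Lambda x$. Let $u\in\Hrad$ be
nonnegative and nonzero, and write $s=s(u)$ and $f=f(u)$. Then
\begin{equation}\label{eq:surplus}
 E(u)-\lambda\norm u^2+K^2sf^2\ge(1-Ks)_+^2\frac{f^2}s.
\end{equation}
Equality holds only if $x=1$ and $u$ is a multiple of $\rho$.
\end{proposition}

Put $\zeta=(3\Lambda/2)^{1/2}=3.6278\ldots$. The following lemma covers the
functions that Proposition~\ref{prop:ray} does not reach. It is not sharp.

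\begin{lemma}\label{lem:crude}
Suppose that $\{u>0\}$ is an interval, $\norm u=1$, and $f\ge\zeta s$. Then
\begin{equation}\label{eq:crude}
 E(u)+4\zeta f-f^2/s>L_*.
\end{equation}
\end{lemma}

\begin{proof}
Let $I=\{u>0\}$ have length $\ell$. Lemma~\ref{lem:interval} gives
$E=E(u)\ge5.78/\ell^2$. By~\eqref{eq:product}, the density
$\rho^2/r=c^2r^2\Pi^2$ is log-concave. Hence
\[
 s\ge s_0(\ell):=\min\{1-S(\ell),\,S(1-\ell)\}.
\]
For $k=1,2$, the density remains log-concave after division by $r^k$ or by
$(1-r)^k$. A running weighted mean of a unimodal function is unimodal.
Therefore $s_0/\ell^2$ and $s_0/\ell^3$ have their infimum over any interval
at an endpoint. As $\ell\downarrow0$, the second quotient tends to
$\rho'(1)^2/3=3c^2/(1+L)>3$. The table of $S$ now gives
\[
 s\ge3\ell^3\quad\text{for }\ell\le\tfrac25,\qquad
 s\ge1.57\ell^2\quad\text{for }\tfrac25\le\ell\le\tfrac34.
\]
The case $\ell>\frac34$ does not occur, since it would give
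$\zeta s>3.2>\norm g\ge f$.

For fixed $E$ and $s$, the left-hand side of~\eqref{eq:crude} is concave in
$f$. It suffices to check it at $f=\zeta s$, where it equals $E+3\zeta^2s$,
and at an upper bound for $f$.

Let $\frac25\le\ell\le\frac34$. Then $sE\ge9.07$ and $s\ge\frac14$. At the
lower endpoint,
\[
 E+3\zeta^2s\ge2(9.07\cdot39.48)^{1/2}>37.8>L_*.
\]
At $f=3.2$, the value is at least $46.4-(10.24-9.07)/s>41$.

Let $\ell\le\frac25$. At the lower endpoint,
$E+3\zeta^2s\ge5.78/\ell^2+118\ell^3>43$. For the upper bound on $f$, note
that the mean of $r^2$ over an interval, with weight $\Pi^2$, increases with
both endpoints. The Cauchy--Schwarz inequality thus gives
\[
 \frac{f^2}s\le\frac{\int_I\Pi^2\dd r}{\int_Ir^2\Pi^2\dd r}
 \le\frac{\int_0^\ell\Pi^2\dd r}{\int_0^\ell r^2\Pi^2\dd r}
 \le\frac{c^2\ell}{1-S(\ell)}\le\frac{4.42}{\ell^2}.
\]
The last step uses that $(1-S(\ell))/\ell^3$ decreases and exceeds $5.52$ at
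$\ell=\frac25$. At $f=(4.42s)^{1/2}/\ell$, the left-hand side
of~\eqref{eq:crude} is at least $1.36/\ell^2+52\sqrt\ell>41$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surplus}]
If $Ks\ge1$, both assertions follow from Proposition~\ref{prop:ray}
and~\eqref{eq:linear}. If $Ks<1$, we must show that
\begin{equation}\label{eq:strict}
 E(u)-\lambda\norm u^2+2Kf^2-f^2/s>0.
\end{equation}
Split $u$ along the components of $\{u>0\}$, with data $s_j$ and $f_j$. Then
$Ks_j<1$, $\sum f_j^2\le f^2$, and $\sum f_j^2/s_j\ge f^2/s$. So we may assume
that $\{u>0\}$ is an interval and that $\norm u=1$. The left-hand side
of~\eqref{eq:strict} is then
\[
 E(u)-L_*-f^2/s+\bigl(2\Lambda x+3f^2/x\bigr).
\]
As a function of $x$, the bracket has its minimum $4\zeta f$ at
$x=\nu f/\zeta$. If $f\ge\zeta s$, Lemma~\ref{lem:crude}
gives~\eqref{eq:strict}. If $f<\zeta s$, the bracket is strictly increasing
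for $x\ge\nu s$. At $x=\nu s$ the whole expression is nonnegative, by the
case $Ks=1$ of~\eqref{eq:surplus}. Our $x$ is larger than $\nu s$, so
\eqref{eq:strict} holds.
\end{proof}

\section{Optimality and uniqueness}\label{sec:proofs}

\subsection{The weighted Faber--Krahn inequality}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Set
\[
 x=3\omega(\{u>0\}),\qquad K=\frac\nu x,\qquad\lambda=L_*-2\Lambda x.
\]
Then $\lambda$ is the right-hand side of~\eqref{eq:FK}. For almost every
$\phi$, the restriction $u(\cdot,\phi)$ lies in $\Hrad$. Let $s(\phi)$ and
$f(\phi)$ be its data, both zero if the restriction vanishes. Our choice of
$x$ gives
\begin{equation}\label{eq:length}
 \int_0^{2\pi}Ks\dd\phi=\pi.
\end{equation}
The function $f$ belongs to $H^1(\mathbb S^1)$, with
$f'=\int_0^1u_\phi\rho\dd r/r$. Since $u_\phi=0$ almost everywhere on
$\{u=0\}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:angular}
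 (f')^2\le s\int_0^1u_\phi^2\frac{\dd r}r.
\end{equation}

By~\eqref{eq:length}, $\int_0^{2\pi}(1-Ks)_+\dd\phi\ge\pi$. Choose $w$ with
$0\le w\le(1-Ks)_+$ and $\int_0^{2\pi}w\dd\phi=\pi$, and put
\[
 z(\phi)=f(\phi)\exp\Bigl(i\int_0^\phi w\Bigr).
\]
Then $z(2\pi)=-z(0)$ and $\abs{z'}^2=(f')^2+w^2f^2$. In particular, $z'=0$
almost everywhere on $\{s=0\}$. Proposition~\ref{prop:surplus}
and~\eqref{eq:angular} give
\begin{equation}\label{eq:chain}
 \int_B\bigl(\abs{\nabla u}^2-\lambda u^2\bigr)
 \ge\int_{\{s>0\}}\Bigl(\frac{\abs{z'}^2}s-K^2s\abs z^2\Bigr)\dd\phi.
\end{equation}
The lowest antiperiodic eigenvalue of an interval of length $\ell$ is
$\pi^2/\ell^2$. For $\varepsilon>0$, apply this in the bi-Lipschitz
coordinate $\int_0^\phi(s+\varepsilon)$. By~\eqref{eq:length}, we get
\[
 \int_0^{2\pi}\frac{\abs{z'}^2}{s+\varepsilon}\dd\phi
 \ge\frac{\pi^2}{(\pi/K+2\pi\varepsilon)^2}
 \int_0^{2\pi}(s+\varepsilon)\abs z^2\dd\phi.
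\]
Letting $\varepsilon\downarrow0$ shows that the right-hand side
of~\eqref{eq:chain} is nonnegative. This proves~\eqref{eq:FK}.

The functions~\eqref{eq:state} give equality. Conversely, equality
in~\eqref{eq:FK} forces equality in~\eqref{eq:surplus} for almost every
$\phi$ with $s(\phi)>0$. Hence $x=1$ and $u=\rho(r)f(\phi)$. The open set
$\{f>0\}\subset\mathbb S^1$ then has length $2\pi/3$. Since the Rayleigh
quotient of $u$ is $L$, we have $\int(f')^2=\nu^2\int f^2$. An arc shorter
than $2\pi/3$ has first Dirichlet eigenvalue greater than $\nu^2$. So
$\{f>0\}$ is a single arc, and $f$ is a first eigenfunction of that arc. This
gives~\eqref{eq:state}.

For the last assertion, apply~\eqref{eq:FK} to a nonnegative ground state
of~$D$.
\end{proof}

\subsection{From one cell to three}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cells are disjoint, so $\sum\omega(D_i)\le1$. By Theorem~\ref{thm:FK},
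\begin{equation}\label{eq:sum}
 \sum_{i=1}^3\lambda_1(D_i)
 \ge3L+6\Lambda\Bigl(1-\sum_{i=1}^3\omega(D_i)\Bigr)\ge3L.
\end{equation}
Every $p$-mean with $p\ge1$ dominates the arithmetic mean, and a partition
satisfying~\eqref{eq:cells} has all three eigenvalues equal to $L$. Hence
$\mathfrak L_{3,p}(B)=L$, and every such partition is minimal.

Conversely, let $(D_1,D_2,D_3)$ be minimal for some $p$. Then equality holds
throughout~\eqref{eq:sum}. Let $u_i$ be a nonnegative ground state of $D_i$.
It gives equality in~\eqref{eq:FK}, and $\omega(\{u_i>0\})=\omega(D_i)$. Thus
$u_i$ is a ground state of a sector $\Sigma_i$ of opening $2\pi/3$, and $D_i$
differs from $\Sigma_i$ by a null set. The three sectors are therefore
disjoint. Since $D_i$ is open and $\Sigma_i$ is the interior of its closure,
$D_i\subset\Sigma_i$.

It remains to show that $H^1_0(\Sigma_i)\subset H^1_0(D_i)$, for which we
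follow~\cite[Lemma~5.2]{Sundqvist}. Let $\varphi\in C_c^\infty(\Sigma_i)$.
Then $\varphi/u_i\in C_c^\infty(\Sigma_i)$, and multiplication by this
function maps $H^1_0(D_i)$ into itself. Applying it to $u_i$ gives
$\varphi\in H^1_0(D_i)$. Taking closures proves~\eqref{eq:cells}.
\end{proof}

\end{document}
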